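# A Dichotomy for Directed Multicut Parameterized by the Size of the Cutset

Claude

*Autonomous unpublished manuscript*

**Abstract.** An instance of Directed Multicut consists of a directed graph $G$, a demand graph $H$ on $k$ terminals of $G$, and an integer $p$. The question is whether deleting at most $p$ edges can destroy all $s\to t$ paths for every edge $(s,t)$ of $H$. With parameter $p$, the problem is fixed-parameter tractable (FPT) for skew demand graphs (Chen et al., J. ACM 2008), complete demand graphs (Chitnis, Hajiaghayi and Marx, SODA 2012) and three demands (Hatzel et al., SODA 2023). It is W[1]-hard for four demands (Pilipczuk and Wahlström, SODA 2016).

We determine its complexity for every fixed demand graph. There is a single obstruction, which we call a *crossing* and which involves at most 20 terminals. Instances whose demand graph has no crossing can be solved in time $f(p,k)n^{O(1)}$. For every fixed demand graph with a crossing, the problem is W[1]-hard parameterized by $p$.

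## 1 Introduction

Separating one vertex from another is a minimum cut computation, but in directed graphs separating two pairs is already NP-hard [12]. Marx [17] initiated the study of separation problems parameterized by the size $p$ of the cutset. Undirected Multicut is FPT with this parameter, whatever the demands are [3, 18]. Directed Multicut is W[1]-hard [18], so here one has to ask which patterns of demands are tractable.

The question has been answered one pattern at a time (Figure 1). The *skew pattern of order $r$* has terminals $s_1,\dots,s_r,t_1,\dots,t_r$ and demands $(s_i,t_j)$ for $i\ge j$. Its tractability is the basis of the algorithm for Directed Feedback Vertex Set [5]. Chitnis, Hajiaghayi and Marx [6] solved the complete pattern, which is Directed Multiway Cut, and deduced the case of two demands. They asked about three demands and about the combined parameter $p+k$. These two questions were answered in [15] and [19], respectively.

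| Demand graph | Complexity in $p$ | Paper |
|---|---|---|
| Skew | FPT | Chen et al. [5] |
| Complete; two demands | FPT | Chitnis et al. [6] |
| Three demands | FPT | Hatzel et al. [15] |
| Four disjoint demands | W[1]-hard | Pilipczuk and Wahlström [19] |
| Any fixed $H$ | FPT or W[1]-hard | Theorem 1.1 |

*Figure 1: Directed Multicut by demand graph.*

We find the exact boundary. It is given by a configuration of ten demands, not necessarily distinct, called a crossing (Definition 2.1).

**Theorem 1.1 (main result).**

1. *There is a computable function $f$ and a deterministic algorithm that solves Directed Multicut in time $f(p,k)n^{O(1)}$ whenever the demand graph has no crossing.*
2. *If $H$ has a crossing, then Directed Multicut with the fixed demand graph $H$ is W[1]-hard parameterized by $p$.*

Thus for every class of demand graphs, the problem is either FPT or W[1]-hard parameterized by $p+k$. The demand graphs without a crossing are characterized by finitely many forbidden induced subgraphs, so they can be recognized in polynomial time. The following consequences are derived in Appendix A.

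**Corollary 1.2.**

1. *Directed Multicut is FPT parameterized by $p+k$ if there are no four demands $(s_1,t_1),\dots,(s_4,t_4)$ such that $(s_i,t_j)$ is a non-demand for all $i<j$.*
2. *Let $H$ be a disjoint union of skew patterns of orders $r_1\ge\dots\ge r_q\ge1$. The problem for $H$ is FPT if $q=1$, if $q=2$ and $r_2\le2$, or if $q=3$ and $r_1=1$. It is W[1]-hard in all other cases.*

The first part gives a common explanation for three demands and for Directed Multiway Cut with boundedly many terminals. It also covers new patterns, such as the non-incident point–line pairs of a projective plane. The second part shows that four independent demands are not the only source of hardness. Two skew patterns of order 3 are hard, although they do not even contain an induced matching of three demands.

For complete and skew patterns, the algorithms of [5, 6] do not need $k$ in the parameter. Theorem 1.1(1) cannot be strengthened in this way, as we show in Appendix B.

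**Theorem 1.3.** *On the disjoint unions of a skew pattern of order 2 and a skew pattern of arbitrary order, Directed Multicut is W[1]-hard parameterized by $p$ alone.*

It remains open to classify the infinite classes that are FPT in $p$ alone.

**Our techniques.** The outline of the algorithm is due to Hatzel et al. [15]. Flow-augmentation [16] places each solution edge on a few known paths. Edges shared by two paths are ordered in two ways. If no two orders form a large grid, then twin-width algorithms [1, 2] finish the job. The task is therefore to find an irrelevant edge in a large grid. This is the step of [15] that is specific to three demands, and it relies on shadow removal.

We replace that step. We describe solutions by labels from a lattice. If a solution uses the middle of a homogeneous grid, then its labels switch from one value to another along four known sequences of vertices. In the absence of a crossing, one of these switches lies in a part of the lattice that ends in a chain. Such a switch can be pushed, so in a suitably extremal solution it occurs at one of a few computable places.

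There are two difficulties. Pushing is valid only in a region that depends on the unknown solution. Moreover, we need to push in both directions, and each direction can undo the other. We push first down and then up, and show that the second phase preserves the part of the first that we need. The function $f$ is very large, because we use Ramsey's theorem and first-order model checking.

**Related work.** Pushing along a chain, one level at a time, comes from [5], and treating the two directions in two phases is inspired by [6]. Our hardness proof abstracts the bidirected paths of [19] and uses the standard edge-choice permutation (see [15]). Chekuri and Madan [4] used labelings to study how the approximability of multicut depends on the demand graph. Classifications by demand pattern are known for Directed Steiner Network [10] and for undirected Multicut on surfaces [11]. For Directed Multiway Cut, Chu et al. [7] recently obtained running time $p^{O(p)}n^{O(1)}$.

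## 2 Preliminaries

Graphs are directed unless stated otherwise, and may have parallel edges. An *undeletable* edge stands for $p+1$ parallel edges. We write $\delta^+(X)$ and $\delta^-(X)$ for the sets of edges leaving and entering $X$, and $n$ for the size of the input.

> **Directed Multicut**
>
> *Input:* A graph $G$, a loopless demand graph $H$ on a set $T\subseteq V(G)$ of $k$ terminals, and an integer $p\ge1$.
>
> *Question:* Is there a *multicut* of size at most $p$, that is, a set $S\subseteq E(G)$ such that $G\setminus S$ has no $s\to t$ path for any $(s,t)\in E(H)$?

The reductions between edge and vertex deletion in [6, Section 2.1] preserve $H$ and $p$, so our results hold for both versions. A quantity is *bounded* if it is at most a computable function of $p$ and $k$. *FPT time* refers to the parameter $p+k$.

### 2.1 Crossings and Labelings

Let $\Pi$ be the graph with 16 vertices $a_h^\sigma,b_h^\sigma,c_h^\sigma,d_h^\sigma$, where $h\in\{1,2\}$ and $\sigma\in\{+,-\}$, and with edges
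$$a_h^\sigma\to b_h^\sigma\to c_h^\sigma\to d_h^\sigma\qquad\text{and}\qquad b_h^\sigma\to c_{3-h}^\tau\qquad\text{for all }h,\sigma,\tau .$$
Its ten *critical pairs* are
$$(a_h^+,a_h^-),\quad(a_h^-,a_h^+),\quad(b_h^+,c_h^-),\quad(d_h^+,d_h^-),\quad(d_h^-,d_h^+)\qquad(h=1,2).$$

**Definition 2.1 (crossing).** Assign a demand $(s_\pi,t_\pi)$ to each critical pair $\pi=(x,y)$. Add the vertices of $T$ to $\Pi$, together with the edges $s_\pi\to x$ and $y\to t_\pi$ for every $\pi$. The assignment is a *crossing* of $H$ if the resulting *test graph* has no $s\to t$ path for any demand $(s,t)$.

Unused terminals are isolated in the test graph. Hence $H$ has a crossing if and only if an induced subgraph on at most 20 terminals has one.

An *$H$-order* is a preorder $\preceq$ on $T$ that contains no demand and is inclusion-wise maximal with this property. Let $L$ be its Dedekind–MacNeille completion [9], with equivalent terminals identified. We regard terminals as elements of $L$ and use three standard facts:

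- $L$ is a lattice with at most $2^k$ elements;
- terminals satisfy $s\le t$ in $L$ if and only if $s\preceq t$;
- each element of $L$ is the join of the terminals below it and the meet of the terminals above it.

**Definition 2.2 (labeling).** A *labeling* is a map $\ell:V(G)\to L$ with $\ell(t)=t$ for all $t\in T$. An edge $xy$ is *violated* if $\ell(x)\not\le\ell(y)$. The *cost* of $\ell$ is the number of violated edges.

We abbreviate $\{v:\ell(v)\ge u\}$ to $\{\ell\ge u\}$, and similarly for other conditions.

**Definition 2.3 (rooted).** A labeling $\ell$ is *rooted* if, for every $z\in L$, the tail of each edge entering $\{\ell\le z\}$ is reachable from a terminal by a path avoiding $\{\ell\le z\}$. It is *co-rooted* if, for every $z\in L$, the head of each edge leaving $\{\ell\ge z\}$ reaches a terminal by a path avoiding $\{\ell\ge z\}$.

The *dual* of a notion or statement is obtained by reversing all edges, all demands and the order of $L$. Duality preserves costs and exchanges rooted with co-rooted.

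**Lemma 2.4 (multicuts and labelings).** *The violated edges of a labeling form a multicut. Conversely, let $S$ be a multicut, and extend the reachability relation between terminals in $G\setminus S$ to an $H$-order. For this order, some co-rooted labeling violates only edges of $S$.*

*Proof.* Labels weakly increase along unviolated edges, whereas $s\not\le t$ for every demand $(s,t)$. This proves the first claim.

For the second, let $\mu(v)$ be the meet of the terminals reachable from $v$ in $G\setminus S$. This is a labeling that violates only edges of $S$. If $\mu(y)\not\ge z$, then $y$ reaches a terminal $t\not\ge z$ in $G\setminus S$. All labels on that path are at most $t$, so the path avoids $\{\mu\ge z\}$. ∎

**Lemma 2.5 (crossings in lattices).** *$H$ has a crossing if and only if, for some $H$-order, there is a map $\varphi:V(\Pi)\to L$ with $\varphi(x)\le\varphi(y)$ for every edge $xy$ and $\varphi(x)\not\le\varphi(y)$ for every critical pair $(x,y)$.*

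*Proof.* Given a crossing, extend reachability between terminals in the test graph to an $H$-order. Let $\varphi(x)$ be the join of the terminals that reach $x$. For a critical pair $\pi=(x,y)$ we have $s_\pi\le\varphi(x)$ and $\varphi(y)\le t_\pi$. Hence $\varphi(x)\not\le\varphi(y)$.

Conversely, let $\varphi$ be given and let $\pi=(x,y)$ be critical. There are terminals $s'\le\varphi(x)$ and $t'\ge\varphi(y)$ with $s'\not\le t'$. By maximality, the preorder generated by $\preceq$ and $(s',t')$ contains a demand $(s_\pi,t_\pi)$. Necessarily $s_\pi\preceq s'$ and $t'\preceq t_\pi$. With these demands, $\varphi$ extends to a labeling of the test graph of cost zero. ∎

### 2.2 Known Tools

Let $\Sigma,\Theta$ be disjoint vertex sets. An *augmentation* for $(\Sigma,\Theta)$ is a graph obtained from $G$ by adding undeletable edges, in which the minimum $\Sigma$–$\Theta$ cut has size at most $p$. The next result is stated in [16] for two vertices. The version for sets follows by contracting each set.

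**Theorem 2.6 (flow-augmentation [16]).** *In FPT time one can list $2^{O(p^4\log p)}(\log n)^{O(p^3)}$ augmentations such that every inclusion-wise minimal $\Sigma$–$\Theta$ cut of $G$ of size at most $p$ is a minimum cut in one of them.*

**Theorem 2.7 (important cuts [5, 17]; see [8, Chapter 8]).** *Let $\Theta,A$ be disjoint vertex sets. Consider the sets $R$ with $\Theta\subseteq R\subseteq V(G)\setminus A$ and $|\delta^-(R)|\le p$. In FPT time one can list at most $4^p$ of them, so that every such $R$ whose vertices all reach $\Theta$ inside $R$ is contained in a listed set.*

An *$N$-division* of a matrix splits its rows and its columns into $N$ intervals each, which gives $N^2$ *zones*.

**Theorem 2.8 (twin-width [1, 2]).** *Let $F$ be an undirected graph with a given vertex order. Suppose that every $N$-division of its adjacency matrix has a constant zone. Then one can decide whether $F$ has an $s$-clique in time $f'(N,s)|V(F)|^{O(1)}$, where $f'$ is computable.*

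Indeed, the hypothesis bounds the grid rank, and hence the twin-width, of the ordered graph. A contraction sequence is computed by [1], and the model checking algorithm of [2] applies.

## 3 Overview of our Algorithm

We try every $H$-order. Fix one, and for $t\in T$ put $\Theta_t=\{s\in T:s\le t\}$ and $\Sigma_t=T\setminus\Theta_t$.

**Frames.** For a labeling $\ell$, let $Y_t$ be the set of vertices that reach a terminal by a path inside $\{\ell\le t\}$. Let $K_t=\delta^-(Y_t)$.

**Definition 3.1 (frame).** A *frame* specifies, for each $t\in T$, an augmentation $G_t$ for $(\Sigma_t,\Theta_t)$ and a maximum family of edge-disjoint $\Sigma_t\to\Theta_t$ paths in $G_t$. These are the *flow paths of $t$*. The frame *fits* $\ell$ if $K_t$ is a minimum $\Sigma_t$–$\Theta_t$ cut of $G_t$ for every $t$.

**Lemma 3.2.** *If $\ell$ is rooted, then $K_t$ is a minimal $\Sigma_t$–$\Theta_t$ cut of $G$, and all its edges are violated.*

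*Proof.* The set $Y_t$ contains $\Theta_t$ and avoids $\Sigma_t$, so $K_t$ is a cut. Let $xy\in K_t$. Then $\ell(x)\not\le t$, since otherwise $x\in Y_t$. So $xy$ is violated. There is a path from $\Sigma_t$ to $x$ avoiding $\{\ell\le t\}$, and a path from $y$ to $\Theta_t$ inside $Y_t$. Neither uses an edge of $K_t$, which proves minimality. ∎

Consequently, the lists of Theorem 2.6 yield a fitting frame for every rooted labeling of cost at most $p$. They also yield a fitting dual frame for every co-rooted one.

A *$t$-side* is a set $X$ with $\Sigma_t\subseteq X\subseteq V(G)\setminus\Theta_t$ whose outgoing edges in $G_t$ form a minimum cut. These edges belong to $G$, one on each flow path. Thus a flow path leaves $X$ once and never returns.

The $t$-sides are closed under union and intersection. An edge $e$ that leaves some $t$-side is a *bottleneck*. We denote the smallest and largest such sides by $X^-(e)$ and $X^+(e)$, and both can be computed in polynomial time. We use the following standard consequences.

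- **(F1)** Every side containing the tail of $e$ contains $X^-(e)$. Every side avoiding the head of $e$ is contained in $X^+(e)$. In particular, both sets grow as $e$ moves along a flow path.
- **(F2)** A choice of one bottleneck on each flow path of $t$ is a minimum cut if and only if, for all chosen $e$ and $e'$, the head of $e'$ is outside $X^-(e)$.
- **(F3)** If the frame fits $\ell$, then the set $X_t^*$ reachable from $\Sigma_t$ in $G_t\setminus K_t$ is a side. It satisfies $\delta^+(X_t^*)=K_t$ and is disjoint from $Y_t$.

**Grids.** The difficulty of the problem is that the cuts of different terminals may share edges.

**Definition 3.3 (grid).** Let $P,P'$ be flow paths of distinct terminals $t,t'$. An *$N$-grid* for $P,P'$ is a family of edges $g_{ij}$, $1\le i,j\le N$, that are bottlenecks on both paths and satisfy the following. The edge $g_{ij}$ precedes $g_{i'j'}$ on $P$ whenever $i<i'$, and on $P'$ whenever $j<j'$.

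The next lemma is the core of the paper. Its proof is deferred to Section 5.

**Lemma 3.4 (irrelevant edge).** *There are a bounded integer $N\ge4$ and an FPT-time procedure* Irrelevant *that takes an $H$-order, a frame, a dual frame and an $N$-grid, and returns an edge of the grid, with the following guarantee.*

*For every yes-instance in which $H$ has no crossing, there are an $H$-order, a rooted labeling $\ell$ and a co-rooted labeling $\alpha$, both of cost at most $p$, with this property. If the frame fits $\ell$ and the dual frame fits $\alpha$, then for every $N$-grid on flow paths of $t$ and $t'$, the returned edge is not in $K_t\cap K_{t'}$. Here the cuts are those of $\ell$.*

**The Algorithm.**

> **Algorithm 1.** Try all choices in Steps 1–3.
>
> 1. Choose an $H$-order.
> 2. Choose a frame and a dual frame from the lists of Theorem 2.6.
> 3. Partition the flow paths of the frame into at most $p$ classes, with no two paths of the same terminal in one class.
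> 4. Let the *domain* of a class consist of the edges that are bottlenecks on all its paths.
> 5. While some domain contains an $N$-grid for two paths of its class, remove from this domain the edge returned by Irrelevant.
> 6. Accept if one can select an edge from each domain so that, for each $t$, the edges selected for the flow paths of $t$ form a minimum cut of $G_t$.
>
> Reject if no choice leads to acceptance.

Note that Step 5 changes only the domains, not the graph.

**Lemma 3.5.** *If $H$ has no crossing, then Algorithm 1 is correct.*

*Proof.* A selection in Step 6 has at most $p$ edges and separates $\Sigma_t$ from $t$ for every $t$. It is therefore a multicut.

For a yes-instance, take the order and the labelings of Lemma 3.4, together with fitting frames. Each flow path of $t$ contains exactly one edge of $K_t$. Group the flow paths according to this edge. By Lemma 3.2 there are at most $p$ classes. By Lemma 3.4 the edge that defines a class is never removed from its domain. Hence Step 6 accepts. ∎

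**Lemma 3.6.** *Algorithm 1 can be implemented in FPT time.*

*Proof.* Up to a bounded factor, there are $(\log n)^{O(kp^3)}$ choices. This is at most a bounded multiple of $n$. A domain with two linear orders is a permutation, and an $N$-grid is an occurrence of one of boundedly many patterns. Such an occurrence can be found in FPT time [14].

For Step 6, form a graph $F$ whose vertices are the pairs $(P,e)$, where $P$ is a flow path and $e$ lies in the domain of its class. For $P\ne P'$, make $(P,e)$ and $(P',e')$ adjacent, with two exceptions:

- the paths are in the same class and $e\ne e'$;
- the paths belong to the same terminal and $e,e'$ fail the condition of (F2).

We need a clique with one vertex for each of the at most $pk$ flow paths. Order the vertices path by path, following each path in its own order. We claim that inside the block of any two paths, $N$ row intervals and $N$ column intervals always give a constant zone.

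For two paths of one class, a 1 in every zone would give an $N$-grid. For two paths of one terminal, the block is the conjunction of two relations, each monotone in both arguments by (F1). A monotone relation is non-constant on at most $2N-1$ zones, and $4N-2<N^2$. All remaining blocks are constant. This proves the claim.

In a $pk(N+1)$-division of the whole matrix, some $N$ row intervals lie within a single path, and so do some $N$ column intervals. So there is a constant zone, and Theorem 2.8 applies. ∎

Lemmas 3.5 and 3.6 give Theorem 1.1(1).

## 4 Saturated labelings and pushing

This section holds for every demand graph and every $H$-order. Its goal is Lemma 4.8, which restricts where the labels of an extremal solution can switch.

### 4.1 Moves

**Definition 4.1 (free pair).** A pair $(u,w)\in L^2$ is *free above* if every $u'\ge u$ is comparable with every $w'\ge w$. The dual notion is *free below*.

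A pair that is free above remains so when its entries are increased. If $w\le u$ and $(u,w)$ is free above, then the elements above $u$ form a chain.

**Definition 4.2 (move).** Let $\ell$ be a labeling, let $u\in L$, and put $U=\{\ell\ge u\}$. Let $R$ be a nonempty set of nonterminals outside $U$, each reachable from $U$ inside $U\cup R$. *Raising $R$* replaces $\ell(v)$ by $\ell(v)\vee u$ for all $v\in R$. This is a *move* if it does not increase the cost and at least one of the following holds:

- **(a)** every edge leaving $R$ ends in $U$;
- **(b)** $R\subseteq\{\ell\ge w\}$ for some $w\le u$ such that $(u,w)$ is free above.

A labeling is *saturated* if it admits no move.

Moves increase labels, so every sequence of moves is finite. They are used only in the analysis.

**Lemma 4.3.** *A move takes a rooted labeling to a rooted labeling. Every saturated labeling is co-rooted.*

*Proof.* Let a move take a rooted $\ell$ to $\ell'$, and let $xy$ enter $\{\ell'\le z\}$. A path that avoids $\{\ell\le z\}$ also avoids $\{\ell'\le z\}$. So if $\ell(x)\not\le z$, rootedness of $\ell$ provides the required path to $x$.

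Otherwise $x\in R$ and $u\not\le z$. Take a path from $U$ to $x$ inside $U\cup R$. It avoids $\{\ell'\le z\}$, and one of its edges enters $\{\ell\le z\}$. The tail of that edge is reachable from a terminal avoiding $\{\ell\le z\}$. From there we follow the path to $x$.

For the second claim, let $xy$ leave $U=\{\ell\ge u\}$. Let $R$ be the set reachable from $y$ avoiding $U$, and suppose that it contains no terminal. An edge with tail in $R$ has its head in $R\cup U$, so raising $R$ joins both of its labels with $u$. Hence no new edge is violated, and we have a move of type (a). ∎

**Lemma 4.4 (protected paths).** *Let $\ell$ be obtained from $\alpha$ by moves, and let $(b^+,b^-)$ be a pair that is not free above. Let $P$ be a path inside $\{\alpha\le b^-\}\cap\{\ell\le b^+\}$ whose last vertex is in $\{\ell\le b^-\}$. Then all of $P$ lies in $\{\ell\le b^-\}$.*

*Proof.* Otherwise, consider the first move that gives some vertex $z$ of $P$ a label not below $b^-$. It has $z\in R$ and $u\not\le b^-$. Just before this move, $P$ is disjoint from $U$.

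If the move has type (a), then $P$ stays in $R$ from $z$ onwards. Its last vertex receives a label above $u$, a contradiction. If the move has type (b), then $w\le b^-$ and $u\le\ell(z)\le b^+$. Thus $(b^+,b^-)$ is free above, again a contradiction. ∎

### 4.2 Pushing

Fix $u\in L$, a vertex set $Q$, and a set $D$ of edges with both ends in $Q$. Let $G^D$ be obtained from $G$ by redirecting every edge of $D$ to a new vertex. A set is *allowed* if it is contained in $Q$ and all its terminals are at least $u$.

For an allowed set $A$, let $\rho(A)$ be the minimum number of edges of $G^D$ leaving an allowed superset of $A$. Let $\operatorname{cl}(A)$ be the largest superset attaining this minimum, which exists by submodularity. Both can be computed in polynomial time.

- **(C1)** There are edge-disjoint paths in $G^D$ starting in $A$, one ending with each edge that leaves $\operatorname{cl}(A)$, and otherwise running inside $\operatorname{cl}(A)$.
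- **(C2)** If $A\subseteq A'$ are allowed, then $\rho(A)\le\rho(A')$. Equality implies $\operatorname{cl}(A)=\operatorname{cl}(A')$.

Fact (C1) is Menger's theorem. In the equality case of (C2), $\operatorname{cl}(A')$ is a minimizer for $A$, so it lies in $\operatorname{cl}(A)$. The latter is then a minimizer for $A'$.

In the next two lemmas we assume the following setting.

> $\ell$ is saturated and has cost at most $p$; $\;w\le u$ and $(u,w)$ is free above; $\;Q\subseteq\{\ell\ge w\}$ and $|\delta^+(Q)|\le p$. $\qquad(*)$

We use the notation
$$U=\{\ell\ge u\},\qquad J=\{w\le\ell<u\}.$$
Freeness gives $\{\ell\ge w\}=U\cup J$. Let $\Lambda$ be the set of vertices that reach a terminal inside $J$. Let $D_u$ be the set of violated edges $xy$ with $x,y\in Q$ and $\ell(x)>u$.

**Lemma 4.5 (pushing).** *Assume $(*)$, and take closures with respect to $(u,Q,D_u)$. Every $A\subseteq Q\setminus\Lambda$ is allowed, and no edge goes from $U$ to $(\operatorname{cl}(A)\setminus U)\cup(J\setminus\Lambda)$.*

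*Proof.* The terminals of $Q\setminus U$ lie in $\Lambda$, so $A$ is allowed. Put $B=\operatorname{cl}(A)$. The set $(B\setminus U)\cup(J\setminus\Lambda)$ lies in $J$ and contains no terminal. Let $R$ consist of its vertices that are reachable from $U$ through it. We show that raising $R$ to $u$ does not increase the cost. Saturation then forces $R=\emptyset$, as required.

Let $xy$ be a newly violated edge. Then $x\in R$, $y\notin U\cup R$, and $\ell(y)\ge\ell(x)\ge w$. By the definition of $R$, we have $y\in\Lambda\setminus B$. Hence $x\in\Lambda$, and therefore $x\in B$. So $xy$ leaves $B$, and it is not in $D_u$.

Consider the path of (C1) that ends with $xy$. It uses no edge of $D_u$ and starts outside $\Lambda$. At or before $x$, it enters $\Lambda$ by an edge $x'y'$ with both ends in $B$. The vertex $x'$ is not in $J$, since it would then be in $\Lambda$. Thus $x'\in U$ and $y'\in R$.

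The edge $x'y'$ is violated by $\ell$ and is not in $D_u$, so $\ell(x')=u$. After raising, it is no longer violated. As the paths are edge-disjoint, different newly violated edges give different edges $x'y'$. ∎

To use this lemma, the algorithm needs to know $D_u$.

**Lemma 4.6 (listing).** *Given a frame and $u,w,Q$, one can compute in FPT time a bounded list of edge sets with the following property. If $(*)$ holds and the frame fits $\ell$, then $D_u$ is on the list.*

*Proof.* We go down the chain of elements above $u$, starting with $D_\top=\emptyset$ at the top element. Let $t<u'$ be consecutive in this chain. The element $t$ is a terminal, because it is the meet of the terminals above it and these form a nonempty chain.

For each set $D$ on the list for $u'$, take closures with respect to $(u',Q,D)$. For each flow path of $t$, consider the sets $A_e=X^-(e)\cap Q$, where $e$ is a bottleneck on the path. Keep those that are allowed and have $\rho(A_e)\le3p$. By (F1) and (C2), they have at most $3p+1$ different closures. Let $E$ consist of all edges leaving these closures, over all flow paths of $t$. Then $|E|\le3p^2(3p+1)$. Put $D\cup E'$ on the list for $t$, for every set $E'\subseteq E$ of edges inside $Q$.

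It suffices to show that for $D=D_{u'}$, every edge $e=xy\in D_t\setminus D_{u'}$ is in $E$. Note that $(*)$ holds with $u'$ in place of $u$, and define $U,J,\Lambda$ accordingly. We have $\ell(x)=u'$ and $y\in J$. Every label in $J$ is comparable with $t$ and smaller than $u'$, so it is at most $t$. Hence $\Lambda\subseteq Y_t$.

Lemma 4.5 with $A=\emptyset$ shows that $y\in\Lambda$, and so $e\in K_t$. By (F1) and (F3), $X^-(e)$ avoids $Y_t$. Thus $A_e\subseteq Q\setminus\Lambda$. This set is allowed, and
$$\rho(A_e)\le|\delta^+(X^-(e))|+|\delta^+(Q)|+|D|\le3p .$$
Finally, $x\in A_e\cap U$ and $y\notin U$, so Lemma 4.5 gives $y\notin\operatorname{cl}(A_e)$. Hence $e\in E$. ∎

### 4.3 Switching points

We first show how to find $Q$.

**Lemma 4.7 (regions).** *Given a vertex set $A$ and $w\in L$, one can list in FPT time at most $4^p$ sets $Q\supseteq A$ with $|\delta^+(Q)|\le p$, with the following property. If $\ell'$ is co-rooted, has cost at most $p$, and satisfies $A\subseteq\{\ell'\ge w\}$, then some listed $Q$ is contained in $\{\ell'\ge w\}$.*

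*Proof.* Let $\Theta=\{t\in T:t\not\ge w\}$. If $A$ meets $\Theta$, then no such labeling exists. Otherwise, for each set $R$ from Theorem 2.7, list the set $Q$ reachable from $A$ avoiding $R$. Then $\delta^+(Q)\subseteq\delta^-(R)$.

Let $R_0$ consist of the vertices that reach a terminal avoiding $\{\ell'\ge w\}$. It contains $\Theta$ and avoids $A$, and all its vertices reach $\Theta$ inside it. Edges entering $R_0$ start in $\{\ell'\ge w\}$, so they are violated. Hence some listed $R$ contains $R_0$. By co-rootedness, every edge leaving $\{\ell'\ge w\}$ ends in $R_0$. The corresponding $Q$ therefore stays inside $\{\ell'\ge w\}$. ∎

**Lemma 4.8 (few switching points).** *There is a bounded integer $g$, independent of $r$, such that given a frame and vertices $v_1,\dots,v_r$, one can compute in FPT time a set $\Gamma(v_1,\dots,v_r)\subseteq\{1,\dots,r-1\}$ of size at most $g$ with the following property.*

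*Let $\ell'\le\ell$ be labelings of cost at most $p$, where $\ell'$ is co-rooted, $\ell$ is saturated, and the frame fits $\ell$. Let $w\le u$, with $(u,w)$ free above. Let $\gamma\in\{1,\dots,r-1\}\setminus\Gamma(v_1,\dots,v_r)$, and suppose that*
$$\ell'(v_i)\ge w\ \text{ for all }i,\qquad \ell'(v_i)\ge u\ \text{ for }i\le\gamma .$$
*Then every path from $v_{\gamma+1}$ to a terminal $t\not\ge u$ contains a vertex that is reachable from $\{v_1,\dots,v_\gamma\}$ inside $\{\ell'\ge w\}\cap\{\ell\ge u\}$.*

*Proof.* Write $A_\gamma=\{v_1,\dots,v_\gamma\}$. Go through all pairs $w\le u$ that are free above, all sets $Q$ from Lemma 4.7 for $A_r$ and $w$, and all sets $D$ from Lemma 4.6. Put $\rho(A)=\infty$ if $A$ is not allowed. Add $\gamma$ to $\Gamma$ whenever
$$\rho(A_\gamma)\le2p\qquad\text{and}\qquad\rho(A_{\gamma+1})>\rho(A_\gamma).$$
Each of the boundedly many choices contributes at most $2p+1$ indices.

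Under the hypotheses, some choice has $Q\subseteq\{\ell'\ge w\}\subseteq\{\ell\ge w\}$ and $D=D_u$. The set $Q\cap U$ is allowed and contains $A_\gamma$. Every edge that leaves it in $G^D$ either leaves $Q$ in $G$ or is violated by $\ell$. Thus $\rho(A_\gamma)\le2p$. Since $\gamma\notin\Gamma$, fact (C2) gives $v_{\gamma+1}\in\operatorname{cl}(A_\gamma)$.

A path from $v_{\gamma+1}$ to $t\not\ge u$ must leave $\operatorname{cl}(A_\gamma)$. By (C1), the tail of an edge by which it leaves is reached from $A_\gamma$ by a path inside $\operatorname{cl}(A_\gamma)\subseteq Q$. As $A_\gamma\subseteq U$, Lemma 4.5 shows that this second path stays in $U$. ∎

We write $\Gamma^*$ for the set that the dual lemma computes from a dual frame.

## 5 Proof of Lemma 3.4

**The labelings.** Start with a co-rooted labeling of cost at most $p$ from Lemma 2.4. Apply dual moves as long as possible, and call the result $\alpha$. By the dual of Lemma 4.3, $\alpha$ is both co-rooted and rooted. Next apply moves to $\alpha$ as long as possible, and call the result $\ell$.

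Then $\alpha\le\ell$, and $\ell$ is saturated, rooted and co-rooted. Both labelings have cost at most $p$. They are fixed once and for all, independently of any grid.

**The procedure.** Let $(g_{ij})$ be an $N$-grid for flow paths $P$ of $t$ and $P'$ of $t'$. Row $i$ consists of the edges $g_{ij}$. Let $e_i$ and $e_i'$ be its first and last edges on $P$, and consider the $t$-sides
$$X_i=X^-(e_i),\qquad X_i'=X^+(e_i').$$
Both sequences are increasing. Number the flow paths of $t$. Let $y(i,q)$ be the tail of the edge by which path $q$ leaves $X_i$. Let $x(i,q)$ be the head of the edge by which it leaves $X_i'$. For rows $i<i'$ and a column $j$, define
$$\begin{aligned}\mathrm{Out}(i,i',j)&=\{q:\text{the head of }g_{ij}\text{ reaches }y(i',q)\text{ in }G[X_{i'}\setminus X_i]\},\\ \mathrm{In}(i,i',j)&=\{q:x(i,q)\text{ reaches the tail of }g_{i'j}\text{ in }G[X'_{i'}\setminus X'_i]\}.\end{aligned}$$
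Put $r=g+2$. For every $q$ and all rows $i_1<\dots<i_r$, compute also
$$\Gamma\big(y(i_1,q),\dots,y(i_r,q)\big)\qquad\text{and}\qquad\Gamma^*\big(x(i_r,q),\dots,x(i_1,q)\big).\tag{1}$$
Compute the same data with the roles of rows and columns exchanged, using $P'$ and $t'$.

All these data take boundedly many values. Put $m=p(3p+r4^k)$. By the product Ramsey theorem [13], for a sufficiently large bounded $N$ there are $2m+1$ rows and $2m+1$ columns on which the data are homogeneous. That is, $\mathrm{Out}$ and $\mathrm{In}$ are constant, the two sets in (1) depend only on $q$, and the same holds for the column data.

The procedure finds such rows and columns by brute force, renumbers them $0,\dots,2m$, and returns $e=g_{mm}$. The sides $X_i,X_i'$ and the vertices $x(i,q),y(i,q)$ are renumbered along with their rows.

Assume that the frames fit $\ell$ and $\alpha$, and suppose for a contradiction that $e\in K_t\cap K_{t'}$.

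**Four sequences of vertices.** There is a path $P_{\rm out}$ of $G$ from the head of $e$ to a terminal inside $Y_t$. By (F1) and (F3), it avoids $X_m\subseteq X_t^*$. For each $i>m$, it starts in $X_i$ and ends outside $X_i$. It first leaves $X_i$ at some vertex $y(i,q)$, and then $q\in\mathrm{Out}$. Fix an index $q$ that occurs for at least $m/p$ values of $i$, and put $y_i=y(i+1,q)$.

Since $\ell$ is rooted, there is also a path $P_{\rm in}$ of $G$ from a terminal to the tail of $e$ that avoids $\{\ell\le t\}$. It lies in $X_t^*\subseteq X_m'$. For each $i<m$, it starts in $X_i'$ and ends outside $X_i'$. When it leaves $X_i'$ for the last time, it arrives at some vertex $x(i,q')$, and then $q'\in\mathrm{In}$. Fix an index $q'$ that occurs for at least $m/p$ values of $i$, and put $x_i=x(i-1,q')$.

By homogeneity, the following holds for *every* row $1\le i\le2m-1$ and *every* column $j$:

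- $x_i$ reaches the tail of $g_{ij}$ inside $X_i'\setminus X_{i-1}'$;
- the head of $g_{ij}$ reaches $y_i$ inside $X_{i+1}\setminus X_i$.

Call row $i$ *spoiled* if an edge violated by $\ell$ belongs to the row or lies inside one of these two layers. Layers of the same kind are disjoint, so at most $3p$ rows are spoiled. Row $m$ is one of them.

There are at most $4^k$ pairs of labels. By the choice of $m$, we find labels $b_1^\pm,c_1^\pm$ and the following unspoiled rows:

- $r$ *early* rows $i<m$, with $x_i$ on $P_{\rm in}$, $\ell(x_i)=b_1^+$ and $\ell(y_i)=c_1^+$;
- $r$ *late* rows $i>m$, with $y_i$ on $P_{\rm out}$, $\ell(x_i)=b_1^-$ and $\ell(y_i)=c_1^-$.

In particular, $b_1^+\not\le t$ and $c_1^-\le t$. The same argument for columns gives vertices $x_j',y_j'$ and labels $b_2^\pm,c_2^\pm$.

If row $i$ and column $j$ are unspoiled, then each of $x_i,x_j'$ reaches each of $y_i,y_j'$ through $g_{ij}$ without using a violated edge. Therefore
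$$b_h^\sigma\le c_h^\sigma,\qquad b_h^\sigma\le c_{3-h}^\tau,\qquad b_h^+\not\le c_h^-\qquad\text{for all }h,\sigma,\tau.\tag{2}$$

Suppose that, for both $h$, the pair $(c_h^+,c_h^-)$ is not free above and the pair $(b_h^+,b_h^-)$ is not free below. Then there are incomparable elements $d_h^+\ge c_h^+$ and $d_h^-\ge c_h^-$, and incomparable elements $a_h^+\le b_h^+$ and $a_h^-\le b_h^-$. Together with (2), Lemma 2.5 gives a crossing of $H$, contrary to our assumption. So one of the four pairs is free, and by symmetry we may assume that it has $h=1$.

**Case 1: $(c_1^+,c_1^-)$ is free above.** We have $c_1^+\not\le t$ and $c_1^-\le t$, so $c_1^-<c_1^+$. Since $r-1>g$, some $\gamma\in\{1,\dots,r-1\}$ lies outside the common value of $\Gamma$ in (1) for the index $q$. Take the vertices $y_i$ of $\gamma$ early rows and $r-\gamma$ late rows, in increasing order.

Apply Lemma 4.8 with $\ell'=\ell$, $u=c_1^+$ and $w=c_1^-$. Vertex number $\gamma+1$ lies on $P_{\rm out}$. This path ends in a terminal that is at most $t$, and hence not above $c_1^+$. The lemma shows that $P_{\rm out}$ contains a vertex with label at least $c_1^+$. This is impossible, since all its labels are at most $t$.

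**Case 2: $(b_1^+,b_1^-)$ is free below.** We have $b_1^+\not\le t$ and $b_1^-\le c_1^-\le t$, so $b_1^-<b_1^+$. Choose $\gamma\in\{1,\dots,r-1\}$ outside the common value of $\Gamma^*$ in (1) for the index $q'$. Take the vertices $x_i$ of $\gamma$ late rows and $r-\gamma$ early rows, in decreasing order.

Apply the dual of Lemma 4.8 with $u=b_1^-$ and $w=b_1^+$. The dually saturated labeling is $\alpha$. The role of $\ell'$ is played by $\ell$, which is rooted and satisfies $\ell\ge\alpha$. Vertex number $\gamma+1$ lies on $P_{\rm in}$, which starts in a terminal that is not below $b_1^-$. We obtain a vertex $z$ of $P_{\rm in}$ and a path from $z$ to a late $x_i$ inside
$$\{\ell\le b_1^+\}\cap\{\alpha\le b_1^-\}.$$

By (2), the elements $c_2^-$ and $c_1^-$ are incomparable, and they lie above $b_1^+$ and $b_1^-$, respectively. So $(b_1^+,b_1^-)$ is not free above. Lemma 4.4 now gives $\ell(z)\le b_1^-\le t$. This contradicts the choice of $P_{\rm in}$.

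Both cases are impossible, which proves Lemma 3.4. ∎

## 6 Hardness of demand graphs with a crossing

We now prove Theorem 1.1(2). Fix an $H$-order and a map $\varphi$ as in Lemma 2.5, and denote each value of $\varphi$ by the name of its vertex in $\Pi$.

The graph we build has an undeletable edge $s\to t$ for all distinct terminals with $s\preceq t$. By maximality, reachability between terminals is exactly $\preceq$ after any multicut of size at most $p$ is deleted. By Lemma 2.4, it is therefore enough to consider labelings in this lattice that violate no undeletable edge.

We *bound $v$ below by $u$* by adding undeletable edges to $v$ from all terminals below $u$. This forces $\ell(v)\ge u$. Bounding above is dual, and *pinning* means doing both.

**Wires.** A *wire* of length $\nu$ has main vertices $v_0,\dots,v_\nu$. For each $1\le i\le\nu$, it has two further vertices $z_i,z_i'$ and two parallel edges $z_i\to z_i'$. There are undeletable edges from $v_{i-1}$ and $v_i$ to $z_i$, and from $z_i'$ to $v_{i-1}$ and $v_i$. Unless the two parallel edges are violated, $\ell(v_{i-1})=\ell(v_i)$.

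A wire of *type* $(u,w)$, where $u\ne w$, has $v_0$ pinned to $u$ and $v_\nu$ pinned to $w$. Its cost is even and at least 2. If the cost is 2, then the wire has a *position* $\theta\in\{1,\dots,\nu\}$: the label of $v_i$ is $u$ for $i<\theta$ and $w$ for $i\ge\theta$. Every position can be realized at cost 2, by labeling $z_i$ with the join and $z_i'$ with the meet of the two neighboring main labels.

We *link* a wire to another wire of the same length by undeletable edges $v_i\to v_i'$ for all $i$. Suppose that the types satisfy $u\le u'$ and $w\le w'$. Then equal positions violate none of these edges. If $u\not\le w'$, the link forces $\theta\le\theta'$. If $w\not\le u'$, it forces $\theta\ge\theta'$.

**Selectors.** An *$h$-selector* consists of seven wires. Omitting the subscript $h$, their types are
$$(a^+,a^-),\ (b^+,a^-),\ (b^+,b^-),\ (c^+,c^-),\ (d^+,c^-),\ (d^+,d^-),\ (a^+,d^-).$$
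Link each of the first five wires to the next one. We have
$$a^+\not\le a^-,\quad b^+\not\le b^-,\quad b^+\not\le c^-,\quad c^+\not\le c^-,\quad d^+\not\le d^-,$$
so these links force $\theta_1\le\dots\le\theta_6$. Also link the first wire to the seventh, and the seventh to the sixth. Since $a^-\not\le a^+$ and $d^-\not\le d^+$, these links force $\theta_1\ge\theta_7\ge\theta_6$.

Thus a selector costs at least 14. At cost 14 its wires have a common position, and this position is arbitrary. We call the third wire the *input* and the fourth wire the *output*.

**The reduction.** Let $(F,\kappa)$ be an instance of Clique, where $F$ has at least one edge and $V(F)$ is linearly ordered. For $1\le i,j\le\kappa$, let
$$E_{ii}=\{(v,v):v\in V(F)\},\qquad E_{ij}=\{(v,v'):vv'\in E(F)\}\quad(i\ne j).$$
Cell $(i,j)$ contains a 1-selector and a 2-selector of length $|E_{ij}|$. The positions of the $h$-selector stand for the elements of $E_{ij}$, sorted by their $h$-th coordinate.

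For each $\varepsilon\in E_{ij}$, with positions $\iota_1$ and $\iota_2$ in the two selectors, add a single *choice edge* $\varepsilon'\to\varepsilon''$ on two new vertices. For $h=1,2$, add undeletable edges from main vertex $\iota_h-1$ of the $h$-th input to $\varepsilon'$, and from $\varepsilon''$ to main vertex $\iota_h$ of the $h$-th output.

Suppose that both selectors cost 14. If the $h$-selector selects $\varepsilon$, then the choice edge of $\varepsilon$ is violated, because $b_h^+\not\le c_h^-$. If neither selects $\varepsilon$, then both incoming labels are below both outgoing labels, by the edges of $\Pi$. Labeling $\varepsilon'$ with the join of the former and $\varepsilon''$ with the meet of the latter then leaves the choice edge unviolated.

More expensive selectors bring the cost of the cell to at least 30. So a cell always costs at least 29, and cost 29 is attainable exactly when both selectors cost 14 and select the same element. We set $p=29\kappa^2$.

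It remains to make the cells agree. For $v\in V(F)$, let $\nu_{ij}(v)$ be the number of elements of $E_{ij}$ with first coordinate at most $v$. In the first wire of the 1-selector, main vertex $\nu_{ij}(v)$ has label $a_1^-$ if the selected first coordinate is at most $v$, and label $a_1^+$ otherwise. For fixed $i$ and $v$, connect these vertices over all $j$ by undeletable edges in both directions. Do the same for the 2-selectors and second coordinates, with $j$ fixed.

A labeling of cost at most $p$ now exists if and only if there are vertices $v_i,v_j'$ with $(v_i,v_j')\in E_{ij}$ for all $i,j$. The diagonal cells force $v_i=v_i'$, so this holds exactly when $F$ has a $\kappa$-clique. The construction takes polynomial time, which proves Theorem 1.1(2). ∎

## A Crossings in particular demand graphs (Proof of Corollary 1.2)

Name the critical pairs $A_h,A_h',M_h,B_h,B_h'$, in the order in which they are listed in Section 2.1. Write $(x,y)\rightsquigarrow(x',y')$ if $x$ reaches $y'$ in $\Pi$, possibly with $x=y'$. The complete list of these relations is:

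- $A_h\rightsquigarrow A_h'\rightsquigarrow A_h$ and $B_h\rightsquigarrow B_h'\rightsquigarrow B_h$;
- $A_h'\rightsquigarrow M_h\rightsquigarrow B_h'$, $\;A_h\rightsquigarrow B_h'$, and $A_h'\rightsquigarrow B_h$;
- $\pi\rightsquigarrow\pi'$ for all $\pi\in\{A_h,A_h',M_h\}$ and $\pi'\in\{M_{3-h},B_{3-h},B_{3-h}'\}$.

In a crossing, $\pi\rightsquigarrow\pi'$ implies that $(s_\pi,t_{\pi'})$ is not a demand. So the demands assigned to $A_1',M_1,M_2,B_2'$ form the configuration excluded in part 1. This proves that part.

In part 2, no terminal is both a source and a sink of demands, so this necessary condition is also sufficient. Hence a crossing exists if and only if each critical pair can be given a component and an index in it, with indices strictly increasing along $\rightsquigarrow$ within each component. In one direction, take the index of $s_\pi$. In the other, use the demand $(s_i,t_i)$ for index $i$.

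The pairs $M_1$ and $M_2$ need different components, so there is no crossing for $q=1$. For $q=2$, the component of $M_h$ also contains one of $A_{3-h},A_{3-h}'$ and one of $B_{3-h},B_{3-h}'$. So both orders must be at least 3. For $q=3$ and $r_1=1$, there are only three demands, and part 1 applies.

Every other case contains one of the following as an induced subgraph. In each component, the listed sets receive the indices $1,2,\dots$ in order.

- *Orders $(3,3)$.* Use $\{A_1,A_2\},\{M_1\},\{B_1,B_2\}$ in one component and $\{A_1',A_2'\},\{M_2\},\{B_1',B_2'\}$ in the other.
- *Orders $(2,1,1)$.* Use $\{A_1',A_2'\},\{B_1',B_2'\}$ in the first component. Use $\{A_1,M_1,B_1\}$ in the second and $\{A_2,M_2,B_2\}$ in the third.
- *Orders $(1,1,1,1)$.* Use the four sets of the previous case in four separate components. ∎

## B The number of terminals is needed in the parameter (Proof of Theorem 1.3)

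Let the two patterns have terminals $s_i,t_i$ for $i\le r$, and $s_i',t_i'$ for $i\le2$. Place them in $L=\{0,\dots,r\}\times\{0,1,2\}$ as
$$s_i=(i,0),\qquad t_i=(i-1,2),\qquad s_i'=(0,i),\qquad t_i'=(r,i-1).$$
A source $s$ and a sink $t$ form a demand exactly when $s\not\le t$. Every element of $L$ is a join of sources and a meet of sinks. So the induced order is an $H$-order with completion $L$.

We modify the reduction of Section 6, taking $r=|V(F)|^2+3$. The 2-selectors use
$$a^+=b^+=(0,2),\quad a^-=b^-=(1,1),\quad c^+=d^+=(r-1,2),\quad c^-=d^-=(r,1).$$
Each 1-selector is replaced by three wires of length $\nu$, with main vertices $v_i$, $x_i$ and $y_i$. The wire $v$ has type $((1,0),(0,1))$. It is linked to both other wires, and it is the wire used to make the cells agree. We add the following constraints:

- $x_\nu$ is pinned to $(0,1)$;
- $y_0$ is bounded above by $(r,0)$, and $y_\nu$ is bounded below by $(0,1)$;
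- each $y_i$ is bounded below by $(r-1-i,0)$;
- there is an undeletable edge $y_\nu\to x_0$.

The input is $x$. In place of an output, the vertex $\varepsilon''$ is bounded above by $(r-2-\iota_1,2)$.

Each of the three wires has different labels at its two ends, so it costs at least 2. If each costs exactly 2, then the links force $\theta_y\le\theta_v\le\theta_x$. The left part of $x$ then has label at least $(r-1-\theta_y,0)$. Hence every choice edge with $\theta_y\le\iota_1\le\theta_x$ is violated. A cell therefore costs at least $6+14+1=21$. At cost 21, the three positions coincide and both selectors select the same element.

Conversely, realize position $\theta$ by giving $y$ the labels $(r,0)$ and $(r-1-\theta,1)$, and giving $x$ the labels $(r-1-\theta,1)$ and $(0,1)$. All bounds and links are satisfied. The labels of $x$ are below both output labels of the 2-selector. The input labels of the 2-selector are below every bound $(r-2-\iota_1,2)$. If $\iota_1\ne\theta$, the label of $x_{\iota_1-1}$ is below this bound as well.

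So when both selectors select the same element, only its choice edge is violated. The reduction goes through with $p=21\kappa^2$. ∎
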